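\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}
\usepackage[margin=28mm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\sA}{\mathcal A}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sH}{\mathcal H}
\newcommand{\sK}{\mathcal K}
\newcommand{\sL}{\mathcal L}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sz}{\mathrm{Sz}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\FT}{\mathrm{FT}}
\newcommand{\Swan}{\mathsf{Swan}}
\newcommand{\Tr}{\mathrm{Trace}}
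\newcommand{\wt}{\mathrm{wt}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\pr}{\mathrm{pr}}

\begin{document}
\title{Airy sheaves and the Suzuki curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Alp\"oge, Katz, Navarro, O'Brien and Tiep proved that the geometric monodromy groups of certain Airy sheaves of rank $D=2^n(q-1)$, $q=2^{2n+1}$, are either $\Sz(q)$ or $\SL_D$. We give a short proof that needs neither the classification of finite simple groups nor a computer. The proof also decides which of the two groups occurs. In particular, Katz's sheaf $\sF_q$ has geometric monodromy group $\Sz(q)$ for every $q$, as he conjectured.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
Gross \cite{Gross} attached rigid local systems with finite monodromy to the Deligne--Lusztig curves. This led Katz \cite{Ka-ERS} to write down explicit local systems $\sF_q$ on $\A^1/\F_2$ and to conjecture that their geometric monodromy groups are the Suzuki groups $\Sz(q)={}^2B_2(q)$. They belong to the following family, introduced in \cite{AKNOT}.

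Fix $n\ge1$ and put
$$q_0:=2^n,\quad q:=2q_0^2,\quad t:=q-2q_0+1,\quad D:=q_0(q-1),\quad N:=D+1=(q_0+1)t.$$
Witt vectors of length two over an $\F_2$-algebra are added by $[a,b]+[a',b']=[a+a',b+b'+aa']$. Let $\psi_2$ be the character of $W_2(\F_2)=\Z/4\Z$ with $\psi_2([1,0])=i$, and let $\psi(b):=\psi_2([0,b])$. A Witt vector $\xi$ of functions defines a lisse rank one Artin--Schreier--Witt sheaf $\sL(\xi)$, and we write $\sL_{\psi(b)}:=\sL([0,b])$.

Let $f_1(y)$ be a polynomial of degree $q_0+1$ over a finite field $k_0\supseteq\F_2$, and let $f(x):=f_1(x^t)$. With $\pr$ the projection that forgets $x\in\A^1$, define
$$\sF:=R^1\pr_!\,\sL\bigl([x^t,f_1(x^t)+ux]\bigr),\qquad
\sG:=R^1\pr_!\,\sL\bigl([x^t/s,f_1(x^t/s)+x]\bigr),$$
each twisted by $(1-(-1)^ni)^{-\deg}$. These are lisse sheaves of rank $D$, on $\A^1$ with coordinate $u$ and on $\G_m$ with coordinate $s$, and $[t]^\star\sG=\sF|\G_m$. In the notation of \cite{AKNOT}, $\sF$ is $\sF(q,f)$, and for $r\mid t$ the descent $\sG(q,f,r)$ is $[t/r]^\star\sG$. Katz's sheaves $\sF_q$ and $\sG_q$ are obtained when $f_1$ is
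$$f_\star(y):=\sum_{e=1}^n y^{1+2^e}.$$

The main theorem of \cite{AKNOT}, Theorem 8.4 there, says that $\sF(q,f)$ and all the $\sG(q,f,r)$ have the same geometric monodromy group, and that this group is $\Sz(q)$ or $\SL_D$. Its proof, the only one we know of, reduces the finite case to almost quasisimple groups and then goes through the finite simple groups, with the help of a theorem on primitive prime divisors of $t$. For $\sF_8$ the group $\SL_{14}$ is excluded there by a computation of about $7500$ CPU hours, and the case of $\sF_q$ with $q\ge32$ is left open.

We reprove this theorem as Theorem \ref{main}, and show in addition that $\Sz(q)$ occurs exactly when $f_1$ is $f_\star$ or $f_\star+y$, up to Artin--Schreier equivalence and a constant. The simplification comes from determining the polynomial rather than the group, so that no unknown finite group has to be recognized. One linear substitution shows that $\sG_q$ is split by the Suzuki curve (\S\ref{curve}). Conversely, finite monodromy makes the Mellin coefficients of the input sheaf highly divisible by $2$, and each coefficient of $f_1$ can be read off from one such divisibility (\S\ref{digits}). Besides standard $\ell$-adic theory, we quote Stickelberger's theorem, the ramification of the Suzuki curve over its quotient by $\Sz(q)$, two rows of Suzuki's character table, and the classical list of representations of a simple Lie group of dimension at most that of the group. No result of \cite{AKNOT} is assumed.

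Several ideas are borrowed. Airy sheaves with infinite monodromy were analyzed by \v Such \cite[\S11]{Such}, to whom Lemma \ref{small} is due, and our \S\S\ref{back}--\ref{infinite} are a shortened form of the treatment of that case in \cite[\S\S5, 8]{AKNOT}. The identity \eqref{quad} appears in \cite[\S9]{AKNOT}, following van der Geer and van der Vlugt \cite{GV}. Lemma \ref{test} is a variant of the digit sum criteria for finite monodromy in \cite{Ka-RLS} and \cite{RL}. We combine it with Dwork's splitting functions \cite{Dw} and with cyclic carries, as used in \cite{HX}.

\section{Background on Airy sheaves and their descents}\label{back}
Isomorphisms of sheaves are geometric unless stated otherwise. Let $G$ and $H$ be the geometric monodromy groups of $\sF$ and $\sG$, acting on $V$. Then $G$ is normal in $H$, and $H/G$ is cyclic of order dividing $t$.

Write $\xi\sim\xi'$ if $\xi-\xi'$ lies in the image of $F-1$, where $F[a,b]=[a^2,b^2]$. In that case $\sL(\xi)\cong\sL(\xi')$, even arithmetically. For functions, $b\sim b'$ means $[0,b]\sim[0,b']$; thus $b^2\sim b$. Replacing monomials $cy^{2k}$ by $c^{1/2}y^k$ repeatedly, and dropping the constant term, brings $f_1$ to its \emph{reduced form} without changing $\sF$ or $\sG$ geometrically. So in \S\S\ref{back}--\ref{digits} we assume
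$$f_1(y)=\sum_{k\le q_0+1,\ k\text{ odd}}c_ky^k,\qquad c_{q_0+1}\neq0.$$

We use the following facts about the Fourier transform \cite[\S\S1.2, 2.3, 2.4]{Lau}, \cite[Chapter 7]{Ka-ESDE}. Let $\sE$ be lisse on $\A^1$, with all $\infty$-slopes equal to $\sigma>1$. Then $\FT(\sE)$ is lisse on $\A^1$, of rank $(\sigma-1)\operatorname{rank}\sE$, with all $\infty$-slopes $\sigma/(\sigma-1)$, and $\FT(\FT(\sE))\cong\sE$. By stationary phase, the $I(\infty)$-representation of $\FT(\sE)$ depends only on that of $\sE$.

Now $\sF=\FT(\sL)$, where $\sL:=\sL([x^t,f(x)])$ has $\Swan_\infty=\max(2t,N)=N$. So $\sF$ has all slopes $N/D=1+1/D$. As Swan conductors are integers, $\sF$ is $I(\infty)$-irreducible. Hence so is $\sG$, which is tame at $0$ and has all $\infty$-slopes $(q_0+1)/D<1$. Both sheaves are pure of weight zero, with Frobenius traces in $\Q(i)$.

\begin{lem}\label{det}
We have $H\le\SL_D$. Moreover, $\sG$ is the only lisse sheaf on $\G_m/\overline{\F_2}$ with trivial determinant whose pullback by $[t]$ is $\sF|\G_m$.
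\end{lem}
\begin{proof}
The $\infty$-slope of $\det\sG$ is an integer less than $1$. So $\det\sG$ is tame, hence a Kummer sheaf $\sL_\chi$, and $\chi^t=1$ because $\sF$ is lisse at $0$. Over a large finite field, the values of $\chi$ are ratios of Frobenius determinants, so they lie in $\Q(i)$. Since $t$ is odd, $\chi=1$. As $\sF$ is irreducible, any other descent is $\sG\otimes\sL_\rho$ with $\rho^t=1$. Its determinant is $\sL_{\rho^D}$, and $\gcd(t,D)=1$.
\end{proof}

\begin{lem}[\v Such]\label{small}
An irreducible representation $\sE$ of $G$ of dimension less than $D$, viewed as a sheaf on $\A^1$, is $\sL_{\psi(au)}$ for some $a\in\overline{\F_2}$.
\end{lem}
\begin{proof}
The slopes of $\sE$ are at most $1+1/D$ and have denominators less than $D$, so they are at most $1$. For all but finitely many $a$, all slopes of $\sE\otimes\sL_{\psi(au)}$ therefore equal $1$, and its $H^*_c$ vanishes by the Euler--Poincar\'e formula. So the Fourier transform of $\sE[1]$ is an irreducible perverse sheaf with finite support, that is, a delta function.
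\end{proof}

\begin{lem}\label{twist}
The sheaf $\sF\otimes\sL_{\psi(au)}$ is never isomorphic to $\sF^\vee$, and it is isomorphic to $\sF$ only if $a=0$.
\end{lem}
\begin{proof}
By Fourier inversion, such an isomorphism gives $[x\mapsto x+a]^\star\sL\cong\sL^{\mp1}$. For $a=0$, note that $\sL^{\otimes2}\cong\sL_{\psi(x^t)}$ is nontrivial. Let $a\ne0$. We have $\sL=\sL_{\psi(c_{q_0+1}x^N)}\otimes\sL'$ with $\Swan_\infty(\sL')\le q_0t=N-t$. In
$$(x+a)^N+x^N=x\bigl((x^{q_0}+a^{q_0})^{q-1}+x^D\bigr)+a(x+a)^{q_0(q-1)},$$
the first summand has odd degree $N-q_0$, and the second is equivalent to a polynomial of degree $q-1$. Since $N-q_0>\max(N-t,q-1)$, both sheaves $[x\mapsto x+a]^\star\sL\otimes\sL^{\pm1}$ have Swan conductor $N-q_0\neq0$.
\end{proof}

\section{Airy sheaves with infinite monodromy}\label{infinite}
\begin{thm}\label{inf}
If $G$ is infinite, then $G=H=\SL_D$.
\end{thm}
\begin{proof}
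(a) By Lemmas \ref{small} and \ref{twist} and Schur's lemma, every nonzero $G$-submodule of the space $\End^0(V)$ of traceless endomorphisms has dimension at least $D$. Hence $\dim G^\circ\ge D$, and every $G$-stable unital subalgebra of $\End(V)$ of dimension at most $D$ consists of scalars.

Let $G_1$ be a nonscalar normal subgroup of $G$. Its linear span $\sA$ is a semisimple algebra, by Clifford's theorem. The center of $\sA$ has dimension at most $D$, so it is scalar. Thus $\sA$ is a matrix algebra, and its commutant has dimension $D^2/\dim\sA<D$. So the commutant is scalar too, and $G_1$ is irreducible.

\smallskip
(b) Since $G\le\SL_D$, part (a) applies to $G^\circ$, which is therefore irreducible and semisimple. It also applies to the product of the simple factors of $G^\circ$ in one $G$-orbit. Any other simple factor would centralize this product, so there is just one orbit, of length $e$ say. Then $V$ is a tensor product of $e$ representations of the same dimension $d$, and
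$$d^e=D\le\dim G^\circ<ed^2.$$
As $D$ is not a prime power, $d\ge6$, whence $e\le2$. The odd part $q-1$ of $D$ is $3$ modulo $4$, so $D$ is not a square. Thus $G^\circ$ is simple.

Moreover, $V|_{G^\circ}$ is not self-dual. Otherwise $\Hom_{G^\circ}(V,V^\vee)$ would be a one-dimensional $G$-module, hence some $\sL_{\psi(au)}$, and this contradicts Lemma \ref{twist}.

\smallskip
(c) The irreducible representations of a simple group whose dimension is at most that of the group are known from Weyl's dimension formula \cite{AVE}, \cite[\S3]{SK}. Up to duality, those which are not self-dual are the natural module of $\SL_d$, its symmetric and exterior squares, and five others, of dimensions $16$, $27$, $35$, $56$, $64$ (in types $D_5$, $E_6$, $A_6$, $A_7$, $D_7$). These five are excluded since $D=14$ or $D\ge124$.

For a symmetric or exterior square, $2D=2q_0(q-1)$ would be a product of two consecutive positive integers. One of them is $2q_0b$, so $b(2q_0b\pm1)=q-1$ and $b\equiv\mp1\pmod{2q_0}$. But the left side is less than $q-1$ for $b=1$, and greater than $q-1$ for $b\ge2q_0-1$. So $G^\circ=\SL_D$, and Lemma \ref{det} completes the proof.
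\end{proof}

\section{A local system from the Suzuki curve}\label{curve}
Let $X/\F_2$ be the smooth projective model of
$$w^q+w=z^{q_0}A,\qquad A:=z^q+z.$$
We recall its standard properties; see \cite{GKT} and \cite[\S2]{Sk}. The function $z$ has a single pole $P\in X(\F_2)$, of order $q$. The geometric automorphism group of $X$ is the simple group $S:=\Sz(q)$. The stabilizer $B$ of $P$ is a Frobenius group of order $q^2(q-1)$, with kernel of order $q^2$. It acts on $z$ by $z\mapsto az+b$ with $a\in\F_q^\times$, $b\in\F_q$. The cover $X\to X/S\cong\PP^1$ has exactly one branch point besides the image of $P$, and the inertia groups above that point are cyclic of order $t$.

Choose a coordinate $s$ on $X/S$ with its pole under $P$ and its zero at the tame branch point. Both $s$ and $A^{q-1}$ are $B$-invariant, with a pole of order $|B|$ at $P$, so both have a simple pole at the image of $P$ in $X/B$. Hence there is a unique scaling of $s$ for which
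\begin{equation}\label{norm}
s-A^{q-1}\ \text{ is regular at }P.
\end{equation}
By uniqueness, $s\in\F_2(X)$.

\begin{prop}\label{unram}
The pullback of $\sG_q$ by $s:X\to\PP^1$ is unramified at $P$.
\end{prop}
\begin{proof}
Put $R(y):=\sum_{e=1}^ny^{2^e}$ and $W(y):=[y,yR(y)]=[y,f_\star(y)]$, so that $\sG_q$ is defined by the Witt vector $W(x^t/s)+[0,x]$. Since $R$ is additive,
\begin{equation}\label{quad}
W(y+y')=W(y)+W(y')+[0,\langle y,y'\rangle],\qquad\langle y,y'\rangle:=yy'+yR(y')+y'R(y).
\end{equation}
Over $\F_2(X)$, replace the variable $x$ by $\eta$, where
$$x=(A+1)y,\qquad y=y_0+\eta,\qquad y_0:=(z^2+z)^{q_0}.$$
Let $O(z^e)$ stand for $z^e$ times a polynomial in $\eta$ whose coefficients are regular at $P$.

\smallskip
(a) We have $y^{2q_0}=z^{2q}+z^q+\eta^{2q_0}=A(A+1)\bigl(1+O(z^{2-2q})\bigr)$. As $t-1=2q_0(q_0-1)$, it follows that
$$\frac{x^t}{s}=y\cdot\frac{A^{q_0-1}(A+1)^{q-q_0}}{s}\bigl(1+O(z^{2-2q})\bigr)=y\bigl(1+O(z^{2-2q})\bigr),$$
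by \eqref{norm} and because $q-q_0$ is even. Thus $x^t/s=y+\epsilon$ with $\epsilon=O(z^{2q_0+2-2q})$. By \eqref{quad},
$$W(x^t/s)=W(y)+\Xi,\qquad\Xi:=W(\epsilon)+[0,\langle y,\epsilon\rangle].$$
Since $R(y)=O(z^q)$, both entries of $\Xi$ are $O(z^{2q_0+2-q})$. As $q>2q_0+2$, they vanish at $P$.

\smallskip
(b) Next we show that $W(y)+[0,x]\sim W(\eta)+[0,\eta]$. By \eqref{quad}, the difference is
$$[0,\langle y_0,\eta\rangle+A\eta]+W(y_0)+[0,Ay_0]+[0,y_0].$$
The first term is equivalent to $0$, because
$$\langle y_0,\eta\rangle\sim\eta\sum_{e=-n}^ny_0^{2^e}=\eta\sum_{e=0}^{2n}(z^2+z)^{2^e}=\eta A.$$
Clearly $y_0\sim0$. Put $\phi:=z^{2q_0+1}+z^{q_0+1}$. Both $z^{q_0}A$ and $z^{2q_0}A$ are equivalent to $\phi$, so $Ay_0\sim0$. Finally, $(F-1)[z,0]=[z^2+z,z^3+z^2]$ and $R(z^2+z)=z^{2q_0}+z^2$, so
$$W(y_0)\sim W(z^2+z)\sim[0,z^{2q_0+2}+z^{2q_0+1}+z^4+z^2]\sim[0,\phi].$$
On $X$ we have $\phi\sim z^{q_0}A=w^q+w\sim0$.

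\smallskip
(c) By (a), for a small affine neighborhood $U$ of $P$ in $X$, the sheaf $\sK:=\sL(W(\eta)+[0,\eta]+\Xi)$ is lisse on $\A^1\times U$. By (b), $\sH:=R^1\pr_!\sK$ agrees on $U\smallsetminus\{P\}$ with $s^\star\sG_q$, apart from the constant twist. Its stalk
\begin{equation}\label{stalk}
\sH_P=H^1_c\bigl(\A^1/\overline{\F_2},\sL(W(\eta)+[0,\eta])\bigr)
\end{equation}
has dimension $\Swan_\infty-1=q_0$. Over $\overline{\F_2}$, the Leray spectral sequence gives $H^0_c(U,\sH)=H^1_c(\A^1\times U,\sK)$, which vanishes since $\sK$ is lisse on a smooth affine surface. So $\sH$ has no nonzero section supported at $P$. In other words, $\sH_P$ injects into the invariants in $V$ of the inertia group $I(P)$ of $X$ at $P$. But $I(P)$ is normal in $I(\infty)$, with quotient $B$, and $V$ is $I(\infty)$-irreducible. Hence $I(P)$ acts trivially on $V$.
\end{proof}

\begin{thm}\label{suz}
If $f_1=f_\star$ or $f_1=f_\star+y$, then $G=H\cong\Sz(q)$.
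\end{thm}
\begin{proof}
Let $f_1=f_\star$. By Proposition \ref{unram}, $I(\infty)$ acts on $\sG_q$ through an irreducible representation of $B$ of degree $D$. The group $S$ has two complex conjugate irreducible characters $\theta,\bar\theta$ of degree $D$. They take the value $-q_0$ on involutions, $\pm q_0i$ on elements of order $4$, and $0$ on nontrivial elements of order dividing $q-1$ \cite{Suz}. Their restrictions to $B$ are distinct, and they are irreducible since $D^2+(q^2-1)q_0^2=|B|$. As $3D^2>|B|$, the group $B$ has no third irreducible character of degree $D$.

So the $S$-cover $X\to\PP^1$ and one of $\theta,\bar\theta$ define a lisse sheaf $\sG'$ on $\G_m$ with the same $I(\infty)$-representation as $\sG_q$. Its pullback $[t]^\star\sG'$ extends to a lisse sheaf $\sF'$ on $\A^1$ with the same $I(\infty)$-representation as $\sF_q$. By stationary phase, $\FT(\sF')$ and $\FT(\sF_q)$ are lisse of rank one on $\A^1$ and agree on $I(\infty)$. Their ratio is lisse on $\PP^1$, hence trivial. Thus $\sF'\cong\sF_q$. As $S$ is perfect, $\det\sG'$ is trivial, and $\sG'\cong\sG_q$ by Lemma \ref{det}. So $H=S$, and $G=H$ because $H/G$ is cyclic.

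Since $-[y,f_\star]=[y,f_\star+y^2]\sim[y,f_\star+y]$, the polynomial $f_\star+y$ gives $\sF\cong\sF_q^\vee$, and then $\sG\cong\sG_q^\vee$ by Lemma \ref{det}.
\end{proof}

\section{Finite monodromy and binary digits}\label{digits}
In this section we prove the converse of Theorem \ref{suz}. Let $\F:=\F_{2^m}\supseteq k_0$, and let $\hat y$ be the Teichm\"uller lift of $y\in\F$. A residue $j$ modulo $2^m-1$, represented in $[0,2^m-2]$, has a binary expansion $\sum j_l2^l$. We regard the \emph{places} $l$ as points of the circle $\Z/m\Z$. The \emph{digits} of $j$ are the places with $j_l=1$, and $\wt(j)$ is their number.

Let $E(T):=\exp\bigl(\sum_{e\ge0}T^{2^e}/2^e\bigr)=1+T+\cdots\in\Z_2[[T]]$ be the Artin--Hasse series. Define $\pi,\varpi$ in the maximal ideal of $\Z_2[i]$ by $E(\pi)=i$ and $E(\varpi)=-1$. Then $\pi$ is a uniformizer and $\varpi\equiv\pi^2\pmod{\pi^3}$. We normalize the valuation by $\ord(\pi)=1$, so that $\ord(2)=2$. Set
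$$M(y):=\psi_2\bigl(\Tr_{W_2(\F)/W_2(\F_2)}[y,f_1(y)]\bigr),\qquad
\mu_j:=\frac1{2^m-1}\sum_{y\in\F^\times}M(y)\hat y^{-j}.$$

\begin{lem}\label{test}
If $G$ is finite and $j\not\equiv0$, then $\ord(\mu_j)\ge m-2\,\wt(-tj)$.
\end{lem}
\begin{proof}
Each Frobenius on $\sG$ normalizes the finite irreducible group $H$, so some power of it is a scalar $\beta$. Taking traces shows $\beta\in\Q(i)$, and $\beta\bar\beta=1$ by purity. There is only one prime of $\Q(i)$ above $2$, so $\beta$ is a unit there. Hence the Frobenius traces of $\sG$ are $2$-integral. That is, for $s\in\F^\times$, the sum $T(s):=\sum_{x\in\F}M(x^t/s)\psi(\Tr\,x)$ has $\ord\ge m$. Now
$$\sum_{s\in\F^\times}T(s)\hat s^{j}=(2^m-1)\,\mu_j\sum_{x\in\F^\times}\psi(\Tr\,x)\hat x^{tj},$$
and by Stickelberger's theorem the Gauss sum on the right has $\ord=2\,\wt(-tj)$.
\end{proof}

To compute $\mu_j$, take variables $Y_l$ for $l\in\Z/m\Z$. Let $Y_{k,l}$ be the product of the $Y_{l+e}$ over the digits $e$ of $k$, and put
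\begin{equation}\label{Phi}
\Phi:=\prod_{l\in\Z/m\Z}\Bigl(E(\pi Y_l)\prod_kE\bigl(\varpi\hat c_k^{\,2^l}Y_{k,l}\bigr)\Bigr)=\sum_\nu\Phi_\nu Y^\nu .
\end{equation}
The definition of $E$ gives $\prod_lE(T\hat y^{2^l})=E(T)^{\sum_l\hat y^{2^l}}$. Therefore $M(y)$ is the value of $\Phi$ at $Y_l=\hat y^{2^l}$, and
\begin{equation}\label{mu}
\mu_j=\sum\Phi_\nu,\quad\text{summed over all $\nu$ with }\ \sum_l\nu_l2^l\equiv j\pmod{2^m-1}.
\end{equation}

\begin{prop}\label{higher}
Suppose that $G$ is finite. Let $3\le k\le q_0+1$ be odd, with $d$ digits. Then $c_k=1$ if $d=2$, and $c_k=0$ if $d>2$. In other words, $f_1=f_\star+c_1y$.
\end{prop}
\begin{proof}
(a) Take $m=h(2n+1)$, with $h\ge2$ and $\F\supseteq k_0$. Call the $h$ places divisible by $2n+1$ \emph{marked}, and put
$$J:=1+q+\cdots+q^{h-1},\qquad j:=J+(k-1).$$
The digits of $j$ are the marked places and the $d-1\ge1$ digits of $k-1$, which lie in $[1,n]$. Since $qJ\equiv J$,
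$$-tj\equiv(2q_0-2)J-(k-1)-q(k-1)+2q_0(k-1).$$
The digits of the first term are the places congruent to $1,\dots,n$ modulo $2n+1$. The second and third terms each erase $d-1$ of them, and the fourth adds $d-1$ new digits in $[n+2,2n+1]$. So $\wt(-tj)=hn-d+1$, and Lemma \ref{test} gives $\mu_j\equiv0\pmod{\pi^{h+2}}$.

\smallskip
(b) Multiply out \eqref{Phi}. Each term is an integral multiple of a product of $a$ \emph{short} factors $\pi Y_l$ and $b$ \emph{long} factors $\varpi\hat c_{k'}^{\,2^l}Y_{k',l}$, with repetition allowed. It contributes to $\mu_j$ modulo $\pi^{h+2}$ only if the exponents $2^l$ and $2^lk'$ of its factors add up to $j$, and
$$a+2b\le h+1.$$
The digits of a short exponent lie in an arc of length $1$, and those of a long exponent in an arc of length $n+1$. (The length of an arc is its number of places; an arc of length at least $m$ is the whole circle.) If two arcs overlap, then the digits of the sum of the two exponents lie in an arc whose length is the sum of the two lengths. Merge exponents and arcs in this way until the arcs are disjoint. They then contain all the digits of $j$. An arc made from $g$ factors has length at most $g(n+1)$, so it contains at most $g$ marked places. Hence $a+b\ge h$, and so $b\le1$.

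Suppose $b=0$. Then $j$ is a sum of $a\le h+1$ powers of $2$, while $\wt(j)=h+d-1$. So $d=2$, and the factors are those given by the digits of $j$. This term has coefficient $\pi^{h+1}$.

Suppose $b=1$. Then $a+b=h$, so an arc made from $g$ factors contains exactly $g$ marked places. Its length is at most $g+n$, whence $(g-1)(2n+1)+1\le g+n$ and $g=1$. So no merging took place. The short factors supply $h-1$ marked places, and the long factor supplies the remaining one together with the digits of $k-1$. The only marked place within distance $n$ of $[1,n]$ is $0$, so $(k',l)=(k,0)$. This term has coefficient $\pi^{h-1}\varpi\hat c_k$.

Thus, modulo $\pi^{h+2}$, we have $\mu_j\equiv\pi^{h+1}(\hat c_k+1)$ if $d=2$, and $\mu_j\equiv\pi^{h+1}\hat c_k$ if $d>2$. Now apply (a).
\end{proof}

\begin{prop}\label{linear}
Suppose that $G$ is finite and $f_1=f_\star+cy$. Then $c\in\F_2$.
\end{prop}
\begin{proof}
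(a) Put $\lambda:=\max(n+2,4)$ and $L:=\lambda+2n+1$. Take $m=hL$ with $\F\supseteq k_0$, and
$$j:=(3+2^\lambda)\bigl(1+2^L+\cdots+2^{(h-1)L}\bigr).$$
The integer $2^L-1-t(3+2^\lambda)$ equals $32$ if $n=1$, and $q+2q_0-4$ if $n\ge2$. In both cases it has $n$ digits. So $\wt(-tj)=hn$, and Lemma \ref{test} gives $\ord(\mu_j)\ge h(\lambda+1)\ge5h$.

\smallskip
(b) In the present case
$$\Phi=\prod_l\Bigl(E(\pi Y_l)\,E(\varpi\hat c^{\,2^l}Y_l)\prod_{e=1}^nE(\varpi Y_lY_{l+e})\Bigr).$$
So $\Phi_\nu$ is divisible by $\pi^{|\nu|}$, where $|\nu|:=\sum\nu_l$, and modulo $\pi^{|\nu|+1}$ it does not depend on $c$. If the variables in $Y^\nu$ are at distance more than $n$ from those in $Y^{\nu'}$, then $\Phi_{\nu+\nu'}=\Phi_\nu\Phi_{\nu'}$. The coefficient of $Y_0Y_1$ is
\begin{equation}\label{pair}
(\pi+\varpi\hat c)(\pi+\varpi\hat c^2)+\varpi\equiv(\pi^2+\varpi)+\pi^3(\hat c+\hat c^2)\pmod{\pi^4},
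\end{equation}
which is divisible by $\pi^3$.

For $\nu$ as in \eqref{mu}, define the carries $\gamma_l:=(2^m-1)^{-1}\sum_{e=0}^{m-1}(\nu_{l+e}-j_{l+e})2^e$. They are integers greater than $-1$, hence nonnegative, and
$$\nu_l+\gamma_l=j_l+2\gamma_{l+1},\qquad|\nu|=3h+\sum_l\gamma_l.$$
Cut the circle into $h$ \emph{blocks}, the translates of $[-2n,\lambda]$ by multiples of $L$, and label the places of each block by $[-2n,\lambda]$. If all carries in a block vanish, then $\nu_l=j_l$ for $-2n\le l\le\lambda-1$. In that case $Y_0Y_1$ is at distance more than $n$ from the other variables of $Y^\nu$, and by \eqref{pair} it contributes an extra factor $\pi$. Hence
$$\ord(\Phi_\nu)\ge3h+\sum_l\gamma_l+\#\{\text{blocks with no carry}\}.$$
So modulo $\pi^{4h+1}$ we need only consider those $\nu$ for which the carries in each block add up to at most $1$.

\smallskip
(c) For such $\nu$, a carry can occur only at the places $0,1,\lambda$ of a block. Indeed, $\gamma_l=1$ and $j_l=0$ would force $\gamma_{l+1}\ge1$, with $l+1$ in the same block. So $Y^\nu$ is obtained by choosing, independently in each block, one of
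$$Y_0Y_1Y_\lambda,\qquad Y_{-1}^2Y_1Y_\lambda,\qquad Y_0^3Y_\lambda,\qquad Y_0Y_1Y_{\lambda-1}^2.$$
By (b), in the block $[-2n,\lambda]$ the coefficients of these four monomials add up to $\pi^4(\alpha+\hat c+\hat c^2)$ modulo $\pi^5$, where $\alpha\in\{0,1\}$ is independent of $c$. In the block translated by $pL$, the same holds with $c^{2^{pL}}$ in place of $c$. The monomials chosen in different blocks are at distance at least $2n$, so
$$\mu_j\equiv\pi^{4h}\prod_{p=0}^{h-1}(\alpha+\hat c+\hat c^2)^{2^{pL}}\pmod{\pi^{4h+1}}.$$
By (a), $\alpha+c+c^2=0$. By Theorem \ref{suz}, the argument also applies with $0$ in place of $c$, which shows that $\alpha=0$. Hence $c^2=c$.
\end{proof}

\section{The monodromy groups}
We can now assemble the main theorem.

\begin{thm}\label{main}
Let $n\ge1$ and $q=2^{2n+1}$. Let $f_1$ be any polynomial of degree $2^n+1$ over a finite extension of $\F_2$, and let $f(x)=f_1(x^t)$. Then $\sF(q,f)$ and all its descents $\sG(q,f,r)$, $r\mid t$, have the same geometric monodromy group. This group is $\Sz(q)$ if the reduced form of $f_1$ is $f_\star$ or $f_\star+y$, and it is $\SL_D$ otherwise. In particular, it is $\Sz(q)$ for $\sF_q$ and $\sG_q$.
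\end{thm}
\begin{proof}
We may take $f_1$ reduced. If $f_1$ is $f_\star$ or $f_\star+y$, then $G=H\cong\Sz(q)$ by Theorem \ref{suz}. If not, then $G$ is infinite by Propositions \ref{higher} and \ref{linear}, and $G=H=\SL_D$ by Theorem \ref{inf}. The group of $\sG(q,f,r)$ lies between $G$ and $H$.
\end{proof}

The arithmetic monodromy groups of $\sF_q$ are determined in \cite[\S9]{AKNOT} under the hypothesis that $G$ is finite. By Theorem \ref{main}, that hypothesis always holds. For $q=8$, the answer, which is part of \cite[Theorem 6.1]{AKNOT}, can also be read off from \S\ref{curve}.

\begin{cor}
Over $\F_2$, both $\sF_8$ and $\sG_8$ have arithmetic monodromy group $\Aut(\Sz(8))$.
\end{cor}
\begin{proof}
The substitutions and equivalences in the proof of Proposition \ref{unram} are defined over $\F_2$. Let $g$ be the action on $V$ of Frobenius at $P\in X(\F_2)$. The arithmetic monodromy group of $\sG_8$ is the Zariski closure of $\langle S,g\rangle$. Conjugation by $g$ is the Galois action of Frobenius on the automorphisms of $X$. This is a field automorphism of $S$ of order $3$, and it generates $\mathrm{Out}(S)$. So $g^3$ is a scalar.

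On the two-dimensional subspace \eqref{stalk}, twisted by $(1+i)^{-\deg}$, the Lefschetz formula shows that $g$ has trace $-(1+\psi_2([1,0]))/(1+i)=-1$. Its eigenvalues there are $\beta$ and $\beta\zeta$, with $|\beta|=1$ and $\zeta^3=1$. The equation $\beta(1+\zeta)=-1$ forces $\zeta\ne1$ and $\beta=\zeta$. Hence $g^3=1$, and $\langle S,g\rangle\cong\Aut(S)$. The arithmetic monodromy group of $\sF_8$ is a subgroup that contains $S$ and maps onto $\langle S,g\rangle/S=\mathrm{Gal}(\F_8/\F_2)$, so it is the whole group.
\end{proof}

\end{document}
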